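\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\df}{\mathfrak d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Regularity for the 1-Laplacian in the Heisenberg group]{Regularity and entire solutions for the 1-Laplacian in the first Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a regularity theorem for perimeter minimising sets in the first Heisenberg group, with no a priori assumption on the boundary. The tangent cone is unique at every boundary point. The boundary is an intrinsic Lipschitz graph near every point of the reduced boundary, and the remaining points lie on countably many horizontal curves. Moreover, the boundary has locally finite Euclidean area and is almost everywhere ruled by horizontal segments. We also classify all entire functions of least gradient, which solves the Bernstein problem for minimisers in this group.
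\end{abstract}

\maketitle

\section{Introduction}

A function on an open subset of $\R^n$ has least gradient if no compactly supported perturbation lowers its total variation. Such functions are the weak solutions of
\[
-\dv\bigg(\frac{Du}{|Du|}\bigg)=0 .
\]
Bombieri, De Giorgi and Giusti \cite{BGG} showed that their superlevel sets minimise the perimeter. De Giorgi's regularity theorem therefore describes the level sets, and the results of \cite{SWZ} on uniqueness and continuity rest on this description. In \cite{MRL}, the equation was interpreted by means of a bounded divergence-free field which replaces $Du/|Du|$.

G\'orny \cite{Gor} transferred this formulation to Carnot groups and studied its approximation by nonlocal problems. The next question is what the solutions look like. It leads to the regularity problem for sets minimising the horizontal perimeter, one of the main problems of geometric measure theory in Carnot groups; see \cite{Mon}. Here we treat the first Heisenberg group $\HH$.

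Minimisers in $\HH$ need not be smooth \cite{Pau,CHY07,MSCV,Rit,NGR}, and to our knowledge every earlier description of their boundary starts from a regularity assumption. Rulings by horizontal segments were obtained for $C^1$ surfaces \cite{CHY09,GaR} and for Euclidean Lipschitz graphs \cite{CCM,NSC}. The Bernstein problem was solved for $C^2$ surfaces \cite{BSCV,DGNP,HRR}, for $C^1$ or Euclidean Lipschitz surfaces without characteristic points \cite{GaR,NSC,GiR}, and for ruled intrinsic graphs \cite{You}; for higher dimensions see \cite{GV}. For a general minimiser, the closest result is Monti's theorem \cite{Mon14}: a boundary with small excess agrees with an intrinsic Lipschitz graph outside a set of small measure. The recent proof of Pansu's isoperimetric conjecture in $\HH$ \cite{CKL} works with elliptic approximations and does not assume boundary regularity.

Let $E$ be an arbitrary perimeter minimiser in an open subset of $\HH$, with perimeter measure $\mu$ and horizontal normal $\nu$. We prove the following.
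\begin{enumerate}
\item There are absolute constants $C,\alpha>0$ such that for every unit vector $e$
\[
\|\nu-e\|_{L^\infty(B_r,\mu)}\le C\bigg(\frac1{r^3}\int_{B_{4r}}|\nu-e|^2\,d\mu\bigg)^{\alpha}
\]
(Theorem \ref{thm:sup}). Hence a boundary with small excess is an intrinsic Lipschitz graph, with no exceptional set.
\item At every boundary point, $E$ has a unique tangent cone, which belongs to an explicit list. The normal is continuous on the reduced boundary, and the rest of the boundary is covered by countably many horizontal Lipschitz curves (Theorem \ref{thm:structure}).
\item $E$ has locally finite Euclidean perimeter, and $\mu$-almost every point is interior to a horizontal segment contained in $\partial E$. Functions of least gradient are locally $BV$ in the Euclidean sense (Theorem \ref{thm:ruled}).
\item The entire minimisers are the vertical half-spaces and the sub- and epigraphs of a family of locally Lipschitz functions on $\R^2$, parametrised by the convex solutions of $|\nabla\phi|=1$ (Theorem \ref{thm:entire}).
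\end{enumerate}
Example \ref{ex:cones} contains minimisers with arbitrarily small excess and a line of singular points. Thus the graph in (1) need not be intrinsically $C^1$, and the dimension of the singular set in (2) is optimal.

Everything follows from one estimate. A left translation can be cut off by a contact flow, and minimality makes the cost of this operation quadratic. Consequently, a field which calibrates $E$ almost calibrates its translates. For a vertical translation by $s$, cut off at scale $L$, the cost is $s^2/L$. As this tends to zero when $L\to\infty$, at small scales $E$ is almost calibrated by a field independent of the vertical variable. Such a field is the rotated gradient of a $1$-Lipschitz function on the plane. We show that this function is almost convex or almost concave, with an error which decays like a power of the scale.

The comparison with cut-off translates is a form of the difference quotient method. We took it from Savin and Valdinoci \cite{SV} and from its quantitative version in \cite{CSV}, where it also gives $BV$ estimates for nonlocal minimal surfaces. Variations of the perimeter along contact flows are discussed in \cite{Mon}. Planar calibrations of graphs appear in \cite{CHY07}, and the use of a planar transport problem is analogous to \cite{GRS,DS}.

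Section \ref{sec:prelim} fixes the notation and collects the known results that we use. Section \ref{sec:calib} contains the translation estimate and the construction of the planar potential. Entire solutions are classified in Section \ref{sec:entire}, and the regularity theorems are proved in Section \ref{sec:reg}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Heisenberg group}

We write points of $\HH=\R^2\times\R$ as $p=(z,t)$ with $z=(x,y)$, and we set $\pi(p)=z$ and $Jz=(-y,x)$. The product and the dilations are
\[
(z,t)(z',t')=(z+z',\,t+t'+\langle Jz,z'\rangle),\qquad \delta_r(z,t)=(rz,r^2t).
\]
The left-invariant fields $X=\partial_x-y\partial_t$, $Y=\partial_y+x\partial_t$ and $T=\partial_t$ satisfy $[X,Y]=2T$. The horizontal gradient is $\nabla_H=(X,Y)=\nabla_z+Jz\,T$, and $\dv_H(\zeta_1,\zeta_2)=X\zeta_1+Y\zeta_2$.

We use the distance $d(p,q)=\|p^{-1}q\|$, where $\|(z,t)\|=\max\{|z|,|t|^{1/2}\}$. Its open balls are denoted by $B_r(p)$ and planar discs by $D_r(z)$; the centre is omitted when it is the origin. Thus $B_r=D_r\times(-r^2,r^2)$. The symbol $|p|$ stands for the Euclidean norm, and $C,c$ denote positive absolute constants.

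\subsection{Functions of least gradient}

Let $\Omega\subset\HH$ be open. Suppose that $u\in L^1_{loc}(\Omega)$ and that $D_Hu=(Xu,Yu)$ is a Radon measure. We write $D_Hu=\nu\mu$ with $\mu=|D_Hu|$, and we call $\tau=J\nu$ the \emph{horizontal tangent}. From $[X,Y]=2T$ we get
\begin{equation}\label{eq:curl}
\int\langle\tau,\nabla_H\varphi\rangle\,d\mu=-2\int u\,T\varphi\,dp\qquad\text{for }\varphi\in C_c^\infty(\Omega).
\end{equation}
For $u=\chi_E$ we also write $\nu_E,\tau_E,\mu_E$, and $\partial E$ means the support of $\mu_E$ in $\Omega$. Off $\partial E$, the function $\chi_E$ is locally constant almost everywhere. The \emph{reduced boundary} consists of the points of $\partial E$ at which the $\mu_E$-averages of $\nu_E$ over small balls converge to a unit vector.

\begin{definition}
The function $u$ has \emph{least gradient} in $\Omega$ if $|D_Hu|(A)\le|D_H(u+w)|(A)$ whenever $A\Subset\Omega$ is open and $w$ has bounded horizontal variation and compact support in $A$. A set $E$ is \emph{minimal} if $\chi_E$ has least gradient.
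\end{definition}

By the coarea formula, minimal sets are exactly the local minimisers of the horizontal perimeter. The solutions of the Dirichlet problem considered in \cite{Gor} have least gradient. We use the following known facts. The first three are proved as in the Euclidean case; see \cite{HKLS}, \cite[Section 5.1]{Mon} and \cite{MV15}.

\begin{enumerate}
\item[(F1)] A function of locally bounded horizontal variation has least gradient if and only if almost all of its superlevel sets are minimal.
\item[(F2)] If $0\le u\le1$ has least gradient in $B_r(p)$, then $\mu(B_r(p))\le Cr^3$. If moreover $u=\chi_E$ and $p\in\partial E$, then $\mu(B_r(p))\ge cr^3$.
\item[(F3)] Let $E_j$ be minimal in open sets which eventually contain every compact subset of $\Omega$. A subsequence converges in $L^1_{loc}(\Omega)$ to a minimal set $F$. Along it $\mu_{E_j}\rightharpoonup\mu_F$, and limits in $\Omega$ of points of $\partial E_j$ lie in $\partial F$. By Reshetnyak's continuity theorem, $\int\Psi(p,\tau_{E_j})\,d\mu_{E_j}\to\int\Psi(p,\tau_F)\,d\mu_F$ for $\Psi\in C_c(\Omega\times S^1)$.
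\item[(F4)] If $E\subset\HH$, $\partial E\neq\emptyset$ and $\nu_E\equiv e$, then $E$ is a vertical half-space $\{\langle e,z\rangle>a\}$ \cite{FSSC}.
\item[(F5)] If $\langle\nu_E,e\rangle\ge k>0$ holds $\mu_E$-a.e.\ near $p\in\partial E$, then near $p$ the boundary is an intrinsic Lipschitz graph in the direction $e$ \cite{MV12}.
\end{enumerate}

\subsection{Planar potentials}

A \emph{potential} is a $1$-Lipschitz function $\phi\colon\R^2\to\R$, which we also regard as a function on $\HH$. The \emph{defect} of $u$ with respect to $\phi$ is the distribution
\begin{equation}\label{eq:defect}
\df_{u,\phi}(\beta)=\int\beta\,d\mu+\int\phi\,\langle\tau,\nabla_H\beta\rangle\,d\mu+2\int u\,\phi\,T\beta\,dp .
\end{equation}
We write $\df_{E,\phi}$ when $u=\chi_E$, and $\df_\phi$ when $u$ is fixed.

\begin{lemma}\label{lem:defect}
The defect is a nonnegative Radon measure, with the following properties.
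\begin{enumerate}
\item[(a)] Where $\phi$ is smooth, $\df_\phi=(1-\langle\tau,\nabla\phi\rangle)\mu$. If $\nabla\phi$ belongs to a closed set $\Theta\subset S^1$ a.e.\ in a disc $D$, then $\df_\phi\ge\frac12\dist(\tau,\Theta)^2\mu$ on $D\times\R$.
\item[(b)] If $0\le u\le1$ has least gradient in $B_{2r}(q)$, then for any two potentials
\[
\df_{\phi'}(B_r(q))\le\df_\phi(B_{2r}(q))+Cr^2\sup_{D_{2r}(\pi q)}|\phi-\phi'| .
\]
\item[(c)] We have $\df_{E\cap F,\phi}+\df_{E\cup F,\phi}\le\df_{E,\phi}+\df_{F,\phi}$. If $0\le u\le1$, then $\df_{u,\phi}=\int_0^1\df_{\{u>s\},\phi}\,ds$.
\item[(d)] If $\df_{u,\phi}=0$, then $u$ has least gradient.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula in (a) is \eqref{eq:curl} with $\varphi=\beta\phi$. Since \eqref{eq:defect} is continuous under uniform convergence of $\phi$, mollification shows that $\df_\phi\ge0$. It also gives the inequality in (a), because the mollified gradients lie in the convex hull of $\Theta$. For (b), use (F2) and a cut-off function with $|\nabla_H\beta|\le C/r$ and $|T\beta|\le C/r^2$. The last two terms of \eqref{eq:defect} are linear in $u$, so (c) follows from the submodularity of the perimeter and the coarea formula. These two terms do not change if $u$ is modified inside an open set on which $\beta=1$. This proves (d).
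\end{proof}

\section{Calibrations in the Heisenberg group}\label{sec:calib}

\subsection{The translation estimate}

We begin with a smooth approximate version of the vector field from \cite{MRL,Gor}.

\begin{lemma}\label{lem:calib}
Let $0\le u\le1$ have least gradient in $B_4$ and let $\kappa>0$. There is a smooth field $\zeta\colon B_3\to\R^2$ such that
\[
|\zeta|\le1,\qquad\dv_H\zeta=0,\qquad\int_{B_2}(1-\langle\zeta,\nu\rangle)\,d\mu\le\kappa .
\]
\end{lemma}

\begin{proof}
Fix $A=B_a$ with $3<a<4$ and $\mu(\partial A)=0$. Let $\rho_k$ be smooth probability densities whose supports shrink to the origin, and put $u_k(p)=\int\rho_k(g)u(g^{-1}p)\,dg$. Then $\nabla_Hu_k$ is the corresponding average of the left translates of $\nu\mu$. Set
\[
m_k=\inf\bigg\{\int_A|\nabla_Hu_k+\nabla_H\varphi|\,dp:\ \varphi\in C_c^\infty(A)\bigg\}.
\]
Take an open set $A'$ with $A\Subset A'\Subset B_4$ and a cut-off function $\eta\in C_c^\infty(A')$ equal to $1$ on $A$. Comparing $u$ with $u+\eta(u_k-u)+\varphi$, we find $\mu(A')\le\liminf m_k+2\mu(\overline{A'}\setminus A)$. Shrinking $A'$ gives $\liminf m_k\ge\mu(A)$.

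By the Hahn--Banach theorem in $L^1(A;\R^2)$, there is a Borel field $\xi_k$ on $A$ with $|\xi_k|\le1$, $\dv_H\xi_k=0$ and $\int_A\langle\xi_k,\nabla_Hu_k\rangle\,dp=m_k$. Hence
\[
\int\rho_k(g)\int_{g^{-1}A}\big(1-\langle\xi_k(gp),\nu(p)\rangle\big)\,d\mu(p)\,dg=\int\rho_k(g)\mu(g^{-1}A)\,dg-m_k\longrightarrow0 .
\]
The integrand on the left is nonnegative, so $\zeta(p)=\int\rho_k(g)\xi_k(gp)\,dg$ has the required properties for large $k$.
\end{proof}

\begin{lemma}\label{lem:transl}
For $u$ and $\zeta$ as in Lemma \ref{lem:calib} and every $g\in\HH$ with $|g|\le c$,
\begin{equation}\label{eq:transl}
\int_{B_1}\big(1-\langle\zeta(gp),\nu(p)\rangle\big)\,d\mu(p)\le C|g|^2+\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta=dt+y\,dx-x\,dy$. For a smooth function $\psi$, the field
\[
V_\psi=\psi T+\tfrac12(Y\psi)X-\tfrac12(X\psi)Y
\]
satisfies $\mathcal L_{V_\psi}\theta=(T\psi)\theta$, so its flow preserves the horizontal planes. The right-invariant fields $T$, $X+2yT$ and $Y-2xT$ correspond to $\psi=1$, $2y$ and $-2x$.

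Write $g=s(a_1,a_2,a_3)$ with $s=|g|$, and take $\psi=\eta\,(2a_1y-2a_2x+a_3)$, where $\eta\in C_c^\infty(B_2)$ is fixed and equals $1$ on $B_{3/2}$. Let $\Phi_s$ be the flow of $V_\psi$. If $c$ is small, then $\Phi_s(p)=gp$ for $p\in B_1$.

Let $A_s$ be the matrix of $d\Phi_s$ on horizontal vectors in the frame $X,Y$, and put $M_s=(\operatorname{Jac}\Phi_s)A_s^{-\top}$. A change of variables in the definition of $D_H$ shows that $u_s=u\circ\Phi_s^{-1}$ satisfies $D_Hu_s=(\Phi_s)_\#(M_s\nu\,\mu)$. Therefore
\[
P(s):=|D_Hu_s|(B_2)=\int_{B_2}|M_s\nu|\,d\mu .
\]
We have $M_0=I$, and the $s$-derivatives of $M_s$ are bounded by absolute constants. Hence $|P''(s)|\le C$ for $|s|\le c$, by (F2). Since $P$ has a minimum at $0$, it follows that $P(s)-P(0)\le Cs^2$.

The function $u_s-u$ has compact support in $B_2$ and $\dv_H\zeta=0$. Thus $\langle\zeta,D_Hu_s\rangle$ and $\langle\zeta,D_Hu\rangle$ give the same mass to $B_2$. The nonnegative measure $|D_Hu_s|-\langle\zeta,D_Hu_s\rangle$ therefore has mass at most $Cs^2+\kappa$ in $B_2$. Its mass in $gB_1$ is the left side of \eqref{eq:transl}.
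\end{proof}

\subsection{Reduction to the plane}

\begin{proposition}\label{prop:potential}
Let $0\le u\le1$ have least gradient in $B_L$, and let $0<M\le cL$. There is a potential $\phi$ such that
\[
\df_{u,\phi}(B_M)\le CM^3(M/L)^{1/3}.
\]
\end{proposition}

\begin{proof}
After a dilation we may assume that $L=4$ and that $M=r$ is small. Put $h=r^{5/3}$, take $\zeta$ from Lemma \ref{lem:calib} with $\kappa=h^2$, and define
\[
\bar\zeta(z,t)=\frac1h\int_0^h\zeta(z,t+s)\,ds .
\]
Then $|\bar\zeta|\le1$, $\dv_H\bar\zeta=0$ and $|T\bar\zeta|\le2/h$. By \eqref{eq:transl} with $g=(0,s)$,
\begin{equation}\label{eq:bar}
\int_{B_r}(1-\langle\bar\zeta,\nu\rangle)\,d\mu\le Ch^2=Cr^{10/3}.
\end{equation}
The planar field $\xi=\bar\zeta(\cdot,0)$ satisfies $\dv\xi=-\langle Jz,T\bar\zeta\rangle$, so $|\dv\xi|\le2r/h$ in $D_r$. Let $w=(\int_0^x\dv\xi(x',y)\,dx',0)$. Then $|w|\le2r^2/h=2r^{1/3}$ in $D_r$. The field $\xi'=(\xi-w)/(1+2r^{1/3})$ is divergence-free, $|\xi'|\le1$, and $|\xi'-\bar\zeta|\le Cr^{1/3}$ on $B_r$. Hence $J\xi'=\nabla\phi$ for a smooth $1$-Lipschitz function on $D_r$, which we extend to a potential. Since $\langle\tau,\nabla\phi\rangle=\langle\nu,\xi'\rangle$, the claim follows from \eqref{eq:bar} and (F2).
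\end{proof}

The next proposition shows that a potential with small defect has a special shape.

\begin{proposition}\label{prop:shape}
Let $\ell$ be larger than an absolute constant and put $M=\ell^9$. Suppose that $E$ is minimal in $B_{2M}$, that $0\in\partial E$, and that $\df_{E,\phi}(B_M)\le\ell^{-3}$. Then there is a potential $\Phi$, with $|\nabla\Phi|=1$ a.e.\ and $|\phi-\Phi|\le C/\ell$ on $D_5$, for which one of the following holds:
\begin{enumerate}
\item[(a)] $\Phi$ is affine;
\item[(b)] $\Phi$ is convex or concave, and for every $z\in D_5$ there is a point $(z,t)\in\partial E$ with $|t|\le\ell^{17}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $R>0$, define for $z\in D_R$
\[
\phi^-(z)=\max_{|w|=R}\big(\phi(w)-|z-w|\big),\qquad\phi^+(z)=\min_{|w|=R}\big(\phi(w)+|z-w|\big),
\]
and put $\phi^\pm=\phi$ outside $D_R$. These are potentials, and $\phi^-\le\phi\le\phi^+$. Let $G=\phi^+-\phi^-$. We make two observations.

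(A) If $G(z_0)>4\kappa$, then there is a potential $\phi'$ which equals $\phi$ outside $D_R$ and is constant on $D_{2\kappa}(z_0)$. Indeed, take $\phi'=\max\{\phi^-,\min\{a,\phi^+\}\}$, where $a$ is the mean of $\phi^\pm(z_0)$. By Lemma \ref{lem:defect}(a), $\df_{\phi'}=\mu$ on $D_{2\kappa}(z_0)\times\R$.

(B) If $|z_0|+\rho\le R/2$, then on $D_\rho(z_0)$ the function $\phi$ differs by at most $C(G(z_0)+\rho^2/R)$ from an affine function with unit gradient. To see this, choose points $w$ which realise $\phi^\mp(z_0)$ and expand $|z-w|$ around $z_0$. We obtain unit vectors $e,e'$ such that on $D_\rho(z_0)$
\[
\phi^-(z_0)+\langle e,z-z_0\rangle-\frac{C\rho^2}R\le\phi(z)\le\phi^+(z_0)+\langle e',z-z_0\rangle+\frac{C\rho^2}R .
\]
Hence $\langle e-e',z-z_0\rangle\le G(z_0)+C\rho^2/R$ on this disc, and (B) follows.

Put $h=\ell^{17}$. Below, $\beta(z,t)=\beta_1(z)\beta_2(t)$, where $0\le\beta_i\le1$, $\beta_1\in C_c^\infty(D_{2R})$ and $\beta_1=1$ on $\overline D_R$.

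\smallskip
\emph{Case 1: $\partial E$ meets $\overline D_\ell\times\{t\}$ for all $t\in[1,h]$, or for all $t\in[-h,-1]$.}
Let $R=\ell^3$ and $\kappa=1/\ell$. Choose at least $ch$ points $q_j\in\partial E$ over $\overline D_\ell$ whose heights lie in $[-h,h]$ and differ by at least $4$. On $B_\kappa(q_j)$ the height varies by less than $\kappa^2+\ell\kappa\le2$ from that of $q_j$, so these balls are disjoint. At least $ch\ell^{-4}$ of the points project into a single disc $D_\kappa(z_0)$ with $|z_0|\le\ell$. By (F2),
\begin{equation}\label{eq:tall}
\mu\big(D_{2\kappa}(z_0)\times[-2h,2h]\big)\ge ch\ell^{-7}=c\ell^{10}.
\end{equation}
Take $\beta_2\in C_c^\infty(-3h,3h)$ equal to $1$ on $[-2h,2h]$, with $|\beta_2'|\le2/h$. Over $D_R$ we have $|\nabla_H\beta|\le2R/h$. Covering by balls of radius $R$ centred on the axis gives $\mu(D_R\times[-3h,3h])\le CRh$. If a potential $\phi'$ equals $\phi$ outside $D_R$, then $|\phi'-\phi|\le2R$, and \eqref{eq:defect} yields
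\[
\df_{\phi'}(\beta)\le\df_\phi(\beta)+CR^3\le C\ell^9 .
\]
For large $\ell$, this estimate, \eqref{eq:tall} and (A) force $G(z_0)\le4/\ell$. Now (B) with $\rho=2\ell$ gives (a).

\smallskip
\emph{Case 2: there are $t_-\in[-h,-1]$ and $t_+\in[1,h]$ such that $\partial E$ misses $\overline D_\ell\times\{t_\pm\}$.}
Let $R=\ell$. Near these two discs $\chi_E$ takes constant values $k_\pm$; put $k=k_--k_+$. Choose $\beta_2\in C_c^\infty(t_-,t_+)$ equal to $1$ except so close to $t_\pm$ that $\nabla_H\beta=0$ on the part of $\partial E$ over $\overline D_\ell$. If a potential $\phi'$ equals $\phi$ outside $D_\ell$, then \eqref{eq:defect} gives
\begin{equation}\label{eq:degree}
\df_\phi(\beta)-\df_{\phi'}(\beta)=2k\int(\phi-\phi')\,dz .
\end{equation}

Suppose that $k=0$. Then $\df_{\phi'}(\beta)\le\ell^{-3}$ for all such $\phi'$. Since $\mu(B_{2\kappa})\ge c\kappa^3$, observation (A) with $z_0=0$ and $\kappa=C/\ell$ shows that $G(0)\le C/\ell$. Then (B) with $\rho=5$ gives (a).

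Suppose that $k=1$. Every vertical segment which joins the two discs meets $\partial E$. Taking $\phi'=\phi^-$ in \eqref{eq:degree}, we get $2\int(\phi-\phi^-)\,dz\le\ell^{-3}$. The integrand is nonnegative and $2$-Lipschitz, so it is at most $C/\ell$. Moreover, on $D_5$ the function $\phi^-$ differs by at most $C/\ell$ from
\[
\Phi(z)=\max_{e\in S^1}\big(\langle e,z\rangle+\phi(\ell e)-\ell\big).
\]
This function is convex and $|\nabla\Phi|=1$ a.e., so (b) holds. If $k=-1$, we use $\phi^+$ and obtain a concave $\Phi$.
\end{proof}

\section{Entire solutions}\label{sec:entire}

\subsection{Minimal graphs associated with convex potentials}

Let $\mathcal C$ be the class of convex, non-affine functions $\phi\colon\R^2\to\R$ with $|\nabla\phi|=1$ a.e. An oriented segment is \emph{calibrated} by $\phi$ if $\phi$ increases along it with unit speed.

\begin{lemma}\label{lem:flow}
Let $\phi\in\mathcal C$. The formula
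\[
\int\langle f,d\sigma_\phi\rangle=2\int_{\R^2}\int_0^\infty\big\langle f(z+s\nabla\phi(z)),\nabla\phi(z)\big\rangle\,ds\,dz
\]
defines a measure $\sigma_\phi=\lambda\nabla\phi\,dz$ with $0\le\lambda\in L^\infty_{loc}$ and $\dv\sigma_\phi=2$. If a locally finite vector measure $\sigma$ on $\R^2$ satisfies $\dv\sigma=2$ and
\begin{equation}\label{eq:optimal}
\int b\,d|\sigma|\le-\int\phi\,d\big(\dv(b\sigma)\big)\qquad\text{for all }0\le b\in C_c^\infty(\R^2),
\end{equation}
then $\sigma=\sigma_\phi$.
\end{lemma}

\begin{proof}
By convexity, the ray issuing from a point of differentiability $z$ in the direction $\nabla\phi(z)$ is calibrated, and every calibrated segment extends forward to a calibrated ray. For each compact set $K$, the lengths of calibrated segments ending in $K$ are bounded by a constant $L_K$. Otherwise, a limit of such rays would be a complete calibrated line, and a $1$-Lipschitz function which calibrates a complete line is affine.

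Since $\nabla\phi$ is monotone, the map $z\mapsto z+s\nabla\phi(z)$ does not decrease distances. Hence it pushes the Lebesgue measure to a measure with density at most $1$, and $|\sigma_\phi|\le2L_K\,dz$ on $K$. At a point of differentiability, every calibrated segment has direction $\nabla\phi$. Thus $\sigma_\phi=\lambda\nabla\phi\,dz$. Taking $f=\nabla\varphi$ gives $\dv\sigma_\phi=2$.

For the last statement, take $b=1$ on a large disc $D_R$. Smirnov's theorem \cite{Smi} writes $b\sigma$, without cancellation of mass, as the sum of a divergence-free measure and a superposition $\int\gamma\,d\Pi(\gamma)$ of rectifiable arcs. Their initial and final points are distributed according to the positive and the negative part of $\dv(b\sigma)$. By \eqref{eq:optimal},
\[
|b\sigma|(\R^2)\le\int\big(\phi(\gamma_{\rm end})-\phi(\gamma_{\rm start})\big)\,d\Pi\le\int\operatorname{length}(\gamma)\,d\Pi\le|b\sigma|(\R^2).
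\]
So the divergence-free part vanishes and almost every arc is a calibrated segment. These segments end outside $D_R$, and inside $D_R$ their initial points have density $2$. If $R$ is large, all segments which meet $K$ start in $D_R$. Therefore $\sigma=\sigma_\phi$ on $K$.
\end{proof}

As $\lambda\nabla\phi-z$ is divergence-free, there is a unique locally Lipschitz function $U_\phi$ with $U_\phi(0)=0$ and
\begin{equation}\label{eq:U}
J\nabla U_\phi+z=\lambda\nabla\phi .
\end{equation}
For $F=\{t<U_\phi(z)+a\}$, the measure $D_H\chi_F$ is the lift of $(\nabla U_\phi-Jz)\,dz$ to the graph. Consequently
\begin{equation}\label{eq:graph}
\pi_\#\mu_F=\lambda\,dz,\qquad\tau_F=\nabla\phi\quad\mu_F\text{-a.e.}
\end{equation}
Mollifying $\phi$, we see that $\df_{F,\phi}=0$. By Lemma \ref{lem:defect}(d), $F$ is minimal in $\HH$.

\begin{example}\label{ex:cones}
Let $\Theta\subset S^1$ be a closed set with at least two points. Then $\phi_\Theta(z)=\max_{e\in\Theta}\langle e,z\rangle$ belongs to $\mathcal C$, and $U_\Theta:=U_{\phi_\Theta}$ is positively $2$-homogeneous. The sets
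\[
C_\Theta^+=\{t<U_\Theta(z)\},\qquad C_\Theta^-=\{t>U_{-\Theta}(z)\}
\]
are minimal cones, and their horizontal tangents take values in $\Theta$. Cones of this type were constructed in \cite{NGR}. For $\Theta=S^1$ we get $U_\Theta=0$. For $\Theta=\{(\cos\vartheta,\pm\sin\vartheta)\}$ with $0<\vartheta\le\pi/2$, we get $\lambda=2|y|/\sin\vartheta$ and
\[
U_\Theta=xy-y|y|\cot\vartheta ,
\]
an example from \cite{CHY07}. Its normal oscillates by only $2\vartheta$, but it jumps across the $x$-axis.
\end{example}

\subsection{Classification}

\begin{theorem}\label{thm:entire}
A nonconstant function $u$ has least gradient in $\HH$ if and only if, almost everywhere,
\[
u=f(\langle e,z\rangle)\qquad\text{or}\qquad u=f\big(t-U_\phi(z)\big),
\]
where $f\colon\R\to\R$ is monotone, $e\in S^1$ and $\phi\in\mathcal C$. In particular, the minimal sets in $\HH$ with nonempty boundary are exactly the vertical half-spaces, the sets $\{t<U_\phi(z)+a\}$ with $\phi\in\mathcal C$ and $a\in\R$, and their complements.
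\end{theorem}

\begin{proof}
A half-space has zero defect with respect to an affine potential. By (F1), all the listed functions therefore have least gradient.

Conversely, let $u$ have least gradient. By (F1), so does $w=\frac12+\frac1\pi\arctan u$. Proposition \ref{prop:potential} with $L\to\infty$ gives potentials $\phi_j$ with $\phi_j(0)=0$ and $\df_{w,\phi_j}(B_j)\le1/j$. A subsequence converges locally uniformly to a potential $\phi$ with $\df_{w,\phi}=0$. By Lemma \ref{lem:defect}(c), $\df_{E,\phi}=0$ for almost every superlevel set $E$ of $u$.

Fix such a set with $\partial E\ne\emptyset$. Apply Proposition \ref{prop:shape} to its dilates about a boundary point, and let $\ell\to\infty$. On arbitrarily large discs, $\phi$ is then a uniform limit of convex, or of concave, functions with unit gradient a.e. Hence $|\nabla\phi|=1$ a.e.\ and $\phi$ is convex or concave. If $\phi$ is affine, then by Lemma \ref{lem:defect}(a) and (F4) the superlevel sets are parallel half-spaces, and $u$ has the first form. Otherwise, replacing $(u,\phi)$ by $(-u,-\phi)$ if necessary, we have $\phi\in\mathcal C$. Write $U=U_\phi$ and $F_s=\{t<U+s\}$. It remains to prove that every set $E$ with $\partial E\neq\emptyset$ and $\df_{E,\phi}=0$ is one of the sets $F_s$.

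For $s<s'$, let $G=(E\cup F_s)\cap F_{s'}$. By Lemma \ref{lem:defect}(c), $\df_{G,\phi}=0$. Put
\[
m(z)=\int_s^{s'}\chi_E(z,U(z)+t)\,dt .
\]
The set $\partial G$ lies between two graphs, so we may use test functions which do not depend on $t$ near $\partial G$. This gives $\pi_\#D_H\chi_G=D(U+m)-Jz$. Hence
\[
\sigma:=\pi_\#(\tau_G\mu_G)=JD(U+m)+z,\qquad\dv\sigma=2 .
\]
For the same test functions, the identity $\df_{G,\phi}=0$ reads
\[
\int b\,d(\pi_\#\mu_G)=-\int\phi\,d\big(\dv(b\sigma)\big).
\]
Since $|\sigma|\le\pi_\#\mu_G$, Lemma \ref{lem:flow} yields $\sigma=\sigma_\phi$. The last display then gives $\pi_\#\mu_G=\lambda\,dz$, and \eqref{eq:U} shows that $m$ is constant.

As $s$ and $s'$ were arbitrary, $\chi_E$ is a function of $t-U(z)$. Thus $\chi_G=f(t-U(z))$, where $f=1$ on $(-\infty,s)$ and $f=0$ on $(s',\infty)$. Let $f_\varepsilon$ be a mollification of $f$. Averaging vertical translates does not increase the projection of the total variation, so $\lambda\int|f_\varepsilon'|\,dt\le\lambda$ a.e. Since $\lambda\not\equiv0$, the functions $f_\varepsilon$ and $f$ are nonincreasing. Letting $s\to-\infty$ and $s'\to\infty$, we conclude that $E$ is a vertical translate of $F_0$.
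\end{proof}

\section{Regularity of minimal sets}\label{sec:reg}

\subsection{A pointwise bound for the normal}

We show that, up to a small error, each direction which occurs at some scale also occurs on a set of controlled measure at larger scales. Put $\gamma=1/400$.

\begin{lemma}\label{lem:directions}
Let $E$ be minimal in $B_1(p)$, let $p\in\partial E$ and $0<r\le c$. There is a nonempty closed set $\Xi(p,r)\subset S^1$ such that
\begin{equation}\label{eq:dir1}
\int_{B_r(p)}\dist(\tau,\Xi(p,r))^2\,d\mu\le Cr^{3+4\gamma},
\end{equation}
and such that for every $e\in\Xi(p,r)$ there is $q\in\partial E$ with $d(p,q)\le r^{1/2}$ and
\begin{equation}\label{eq:dir2}
\int_{B_{r^{1+\gamma}}(q)}|\tau-e|^2\,d\mu\le Cr^{3+4\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\ell=r^{-1/100}$, $M=\ell^9$ and $\kappa=\ell^{-1/4}=r^\gamma$. After translating $p$ to the origin and dilating by $1/r$, the set $E$ is minimal in $B_L$ with $L=\ell^{100}$. We have to find $\Xi$, and points $q\in B_M$, for which
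\[
\int_{B_1}\dist(\tau,\Xi)^2\,d\mu\le\frac C\ell,\qquad\int_{B_\kappa(q)}|\tau-e|^2\,d\mu\le\frac C\ell .
\]
Proposition \ref{prop:potential} gives a potential with $\df_\phi(B_M)\le C\ell^{-10/3}\le\ell^{-3}$. Let $\Phi$ be as in Proposition \ref{prop:shape}, and let $\Xi$ be the closure of the set of gradients of $\Phi$ at its points of differentiability in $D_2$. The first inequality follows from Lemma \ref{lem:defect}(a) and (b). If $\Phi$ is affine, it implies the second one with $q=0$.

In the remaining case, passing to $(\HH\setminus E,-\phi)$ if necessary, we may assume that $\Phi$ is convex. Each $e\in\Xi$ is a subgradient of $\Phi$ at some $z_1\in\overline D_2$. For $z\in D_{2\kappa}(z_1+e)$ we therefore have
\[
0\le\Phi(z)-\Phi(z_1)-\langle e,z-z_1\rangle\le|z-z_1|-\langle e,z-z_1\rangle\le C\kappa^2 .
\]
On this disc, $\phi$ thus differs by at most $C(\kappa^2+1/\ell)\le C\kappa^2$ from an affine function with gradient $e$. Choose $q\in\partial E$ over $z_1+e$ with height at most $\ell^{17}$ in absolute value. Then $B_{2\kappa}(q)\subset B_M$, and Lemma \ref{lem:defect}(b) gives
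\[
\frac12\int_{B_\kappa(q)}|\tau-e|^2\,d\mu\le\ell^{-3}+C\kappa^4\le\frac C\ell .\qedhere
\]
\end{proof}

Since $\tau=J\nu$, the next theorem holds equally for $\nu$. It is important for what follows that the constants do not depend on $\Gamma$.

\begin{theorem}\label{thm:sup}
There are absolute constants $C,\alpha>0$ with the following property. If $E$ is minimal in $B_{4r}(p_0)$ and $\Gamma\subset S^1$ is closed and nonempty, then for $\mu$-a.e.\ $p\in B_r(p_0)$
\[
\dist(\tau(p),\Gamma)\le C\bigg(\frac1{r^3}\int_{B_{4r}(p_0)}\dist(\tau,\Gamma)^2\,d\mu\bigg)^\alpha .
\]
In particular, if $r^{-3}\int_{B_{4r}(p_0)}|\nu-e|^2\,d\mu\le c$ for some $e\in S^1$, then $\partial E\cap B_r(p_0)$ is locally an intrinsic Lipschitz graph in the direction $e$.
\end{theorem}

\begin{proof}
We may assume that $p_0=0$ and $r=1$. Denote the integral by $I$. By (F2), $\mu$-almost every point is a Lebesgue point of $\tau$; let $p\in\partial E\cap B_1$ be one. Fix $s\le c$ and put $r_j=2^{-j}s$. By \eqref{eq:dir1} and (F2), $\dist(\tau(p),\Xi(p,r_n))\to0$ as $n\to\infty$. Let $p_n=p$, and let $e_n\in\Xi(p,r_n)$ realise this distance.

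We construct $p_j\in\partial E$ and $e_j\in\Xi(p_j,r_j)$ for $j=n-1,\dots,0$. Given $p_j$ and $e_j$, let $p_{j-1}$ be the point $q$ from \eqref{eq:dir2}. The ball in \eqref{eq:dir2} has measure at least $cr_j^{3+3\gamma}$ and is contained in $B_{r_{j-1}}(p_{j-1})$. Comparing \eqref{eq:dir2} with \eqref{eq:dir1} for $\Xi(p_{j-1},r_{j-1})$, we find $e_{j-1}$ in the latter set with $|e_j-e_{j-1}|^2\le Cr_j^\gamma$. All the centres stay in $B_2$, because $\sum_jr_j^{1/2}\le Cs^{1/2}$. Summing the geometric series gives $|e_n-e_0|\le Cs^{\gamma/2}$.

Finally, \eqref{eq:dir2} for $e_0$ and (F2) give $\dist(e_0,\Gamma)^2\le Cs^\gamma+Cs^{-3-3\gamma}I$. Letting $n\to\infty$, we obtain
\[
\dist(\tau(p),\Gamma)^2\le C\big(s^\gamma+s^{-4}I\big)\qquad\text{for all }0<s\le c .
\]
If $I$ is small, we optimise in $s$ and get the estimate with $\alpha=\gamma/(8+2\gamma)$. Otherwise the estimate is trivial. The last statement follows from (F5).
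\end{proof}

\subsection{Tangent cones and the singular set}

For an open set $A$, let $\Theta_E(A)\subset S^1$ be the $\mu_E$-essential range of $\tau_E$ on $A$. For $p\in\partial E$, the \emph{set of directions} at $p$ is the nonempty compact set
\[
\Theta_E(p)=\bigcap_{r>0}\Theta_E(B_r(p)).
\]
The sets $\Theta_E(B_r(p))$ converge to $\Theta_E(p)$ in the Hausdorff distance as $r\to0$. Theorem \ref{thm:sup} implies that directions cannot be lost in a limit.

\begin{lemma}\label{lem:usc}
Let $E_j\to F$ as in {\rm(F3)}. If $p_j\in\partial E_j$, $e_j\in\Theta_{E_j}(p_j)$, $p_j\to p\in\Omega$ and $e_j\to e$, then $e\in\Theta_F(p)$.
\end{lemma}

\begin{proof}
For small $r$, let $\Gamma=\Theta_F(B_{5r}(p))$. By (F3), $\int_{B_{4r}(p)}\dist(\tau_{E_j},\Gamma)^2\,d\mu_{E_j}\to0$. Theorem \ref{thm:sup} gives $\dist(e_j,\Gamma)\to0$, so $e\in\Gamma$.
\end{proof}

\begin{theorem}\label{thm:structure}
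Let $E$ be minimal in $\Omega$.
\begin{enumerate}
\item[(i)] For every $p\in\partial E$, the sets $\delta_{1/r}(p^{-1}E)$ converge in $L^1_{loc}(\HH)$ as $r\to0$. The limit is a vertical half-space if $\Theta_E(p)$ is a single point. Otherwise it is one of the two cones $C^\pm_{\Theta_E(p)}$.
\item[(ii)] The points with a single direction form the reduced boundary, and $\nu_E$ is continuous on it. The set $\partial E$ is an intrinsic Lipschitz graph near every point $p$ for which $\Theta_E(p)$ lies in an open half-circle, and in particular near every point of the reduced boundary.
\item[(iii)] The points with two directions are covered by countably many horizontal Lipschitz curves. The points with three or more directions form a countable set.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Write $\Theta=\Theta_E(p)$, and let $F$ be a subsequential limit of the rescaled sets. By (F3), $F$ is minimal in $\HH$, $0\in\partial F$ and $\tau_F\in\Theta$ almost everywhere. By Lemma \ref{lem:usc}, $\Theta\subset\Theta_F(0)$. We now use Theorem \ref{thm:entire}. If $F$ is a half-space, then $\Theta$ is a single point, which determines $F$.

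Suppose that $F=\{t<U_\phi\}$ with $\phi\in\mathcal C$. Limits of gradients of a convex function are subgradients, so \eqref{eq:graph} gives
\begin{equation}\label{eq:subdiff}
\Theta_F(q)\subset\partial\phi(\pi q)\qquad\text{for }q\in\partial F .
\end{equation}
In particular $\Theta\subset\partial\phi(0)$, which means that $\phi-\phi(0)\ge\phi_\Theta$. The measure $\lambda\,dz$ has full support, since $\dv\sigma_\phi=2$. Thus $\nabla\phi\in\Theta$ on a dense set. As $\nabla\phi$ is continuous on its domain, $\nabla\phi\in\Theta$ a.e., and so $\phi-\phi(0)\le\phi_\Theta$. Hence $\Theta$ has at least two points and $F=C^+_\Theta$. If $F$ is an epigraph, the same argument for its complement gives $F=C_\Theta^-$.

There are therefore at most two subsequential limits. The rescaled sets depend continuously on $r$ and are precompact as $r\to0$, so the set of limits is connected. This proves (i).

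(ii) If $\Theta_E(p)=\{Je\}$, then $\nu_E\to e$ essentially uniformly at $p$. So $p$ belongs to the reduced boundary, and $\nu_E$ is continuous at $p$. Conversely, at a point of the reduced boundary $r^{-3}\int_{B_r(p)}|\nu_E-e|^2\,d\mu\to0$ for some $e$, and Theorem \ref{thm:sup} gives $\Theta_E(p)=\{Je\}$. If $\Theta_E(p)$ lies in an open half-circle, then so does $\Theta_E(B_r(p))$ for small $r$, and (F5) applies.

(iii) Let $q\ne0$ be a boundary point of $C^\pm_\Theta$. Then $\pi q\neq0$. By \eqref{eq:subdiff}, each direction at $q$ maximises $\pm\langle\cdot,\pi q\rangle$ on $\Theta$. So there are at most two directions at $q$. If $\Theta=\{e_1,e_2\}$ and there are two directions at $q$, then $\pi q\perp e_1-e_2$.

Let $S_k$ be the set of points of $\partial E$ which have two directions at distance at least $1/k$. Let $S_k'$ be the set of points which have three directions at mutual distances at least $1/k$. Suppose that $q_j\in S_k'\setminus\{p\}$ converge to $p\in S_k'$. Rescale at $p$ by $d(p,q_j)$. Lemma \ref{lem:usc} produces a point $q$ of the tangent cone with $\|q\|=1$ and three directions, which is impossible. Hence $S_k'$ is discrete, and so it is countable.

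Now let $p\in S_k$ and $\Theta_E(p)=\{e_1,e_2\}$. One of the coordinates $x,y$, say $x$, is injective on the line $(e_1-e_2)^\perp$. We claim that for some $m\in\mathbb N$
\begin{equation}\label{eq:cone}
d(p,q)\le m\,|x(p)-x(q)|\qquad\text{for all }q\in S_k\cap B_{1/m}(p).
\end{equation}
If not, the same rescaling gives a point $q\neq0$ of the tangent cone with two directions and $x(q)=0$. But then $\pi q=0$, a contradiction. Sort the points $p$ according to $k$, $m$ and the coordinate, and divide each class into countably many pieces of diameter less than $1/m$. By \eqref{eq:cone}, each piece is a Lipschitz image of a subset of $\R$. Since $\HH$ is complete and $d$ is equivalent to a geodesic distance, this parametrisation extends to a Lipschitz curve, which is horizontal.
\end{proof}

\subsection{Euclidean regularity and horizontal segments}

So far we have used only vertical translations in \eqref{eq:transl}. The full estimate controls the Euclidean derivatives of the mollified normal.

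\begin{theorem}\label{thm:ruled}
{\rm(i)} If $u$ has least gradient in $B_{16r}(p)$, then $Tu$ is a measure in $B_r(p)$ and
\[
|Tu|(B_r(p))\le\frac Cr\,|D_Hu|(B_{2r}(p)).
\]
Thus functions of least gradient are locally $BV$ in the Euclidean sense.

{\rm(ii)} If $E$ is minimal, then $\mu_E$-almost every point $p$ is interior to a horizontal segment with direction $\tau_E(p)$ which is contained in $\partial E$.
\end{theorem}

\begin{proof}
Let $E$ be minimal in $B_4$. For small $\delta$, take $\zeta$ from Lemma \ref{lem:calib} with $\kappa=\delta^2$. Let $\rho(g)=\delta^{-3}\rho_0(g/\delta)^2$, where $\rho_0$ is smooth, supported in the Euclidean unit ball, and $\int\rho_0^2=1$. In this proof, $\nabla$ is the Euclidean gradient in $\R^3$.

(i) By (F1), the coarea formula, (F2) and scaling, it suffices to show that $|T\chi_E|(B_{1/4})\le C$. For $p\in B_{1/2}$, put $K(p,q)=\rho(pq^{-1})$ and
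\[
w(p)=\int_EK\,dq,\qquad m(p)=\delta^2+\int K\,d\mu(q),\qquad\omega=\frac{\nabla_Hw}m,\qquad v=\frac{Tw}m .
\]
Since $\nabla_Hw=\int K\nu\,d\mu$, we have $m\nabla\omega=\int(\nu(q)-\omega(p))\otimes\nabla_pK\,d\mu(q)$. The vector $\omega(p)$ minimises $a\mapsto\int K|\nu-a|^2\,d\mu+\delta^2|a|^2$. Compare it with $a=\zeta(p)$, and use $|\nu-\zeta|^2\le2(1-\langle\zeta,\nu\rangle)$ together with \eqref{eq:transl}. This gives
\[
\int_{B_{1/2}}\int K|\nu(q)-\omega(p)|^2\,d\mu(q)\,dp\le C\delta^2 .
\]
Also $\int|\nabla_pK|^2K^{-1}\,dp\le C\delta^{-2}$ for $q\in B_1$. By the Cauchy--Schwarz inequality and (F2),
\begin{equation}\label{eq:omega}
\int_{B_{1/2}}\big(m+m|\nabla\omega|\big)\,dp\le C .
\end{equation}

Let $b=J\omega$, so that $|b|\le1$ and $\dv_H(mb)=-2Tw=-2mv$. Since $T$ commutes with $\nabla_H$ and $b\perp\omega$,
\begin{align*}
m\langle b,\nabla_Hv\rangle&=\langle b,T(m\omega)\rangle-v\langle b,\nabla_Hm\rangle\\
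&=m\langle b,T\omega\rangle+2mv^2+mv\,\dv_Hb .
\end{align*}
With $k(v)=v/\sqrt{1+v^2}$, it follows that
\[
\dv_H\big(k(v)mb\big)=-2mv\big(k(v)-vk'(v)\big)+mk'(v)\big(\langle b,T\omega\rangle+v\,\dv_Hb\big).
\]
Here $k$, $k'$ and $vk'$ are bounded, while $v(k-vk')=v^4(1+v^2)^{-3/2}\ge(|v|-1)/3$. Integrate against a cut-off function and use \eqref{eq:omega}. We obtain $\int_{B_{1/4}}|Tw|\,dp\le C$, and we let $\delta\to0$.

(ii) The statement is local, so we work in $B_{1/4}$. The field $\zeta_\delta(p)=\int\rho(g)\zeta(gp)\,dg=\int\rho(qp^{-1})\zeta(q)\,dq$ is divergence-free, and $\zeta_\delta\to\nu$ in $L^2(B_1,\mu)$ by \eqref{eq:transl}. For a horizontal unit vector $e$, write $\partial_e=\langle e,\nabla_H\rangle$. Derivatives of the kernel have integral zero and size at most $C\delta^{-4}$. Therefore
\[
|\langle\nu(p),\partial_e\zeta_\delta(p)\rangle|\le C\delta^{-4}\int_{|g|\le\delta}\big(1-\langle\zeta(gp),\nu(p)\rangle\big)\,dg .
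\]
By \eqref{eq:transl}, the right side has norm at most $C\delta$ in $L^1(B_1,\mu)$. The equation $\dv_H\zeta_\delta=0$ says that $\langle\tau,\partial_\tau\zeta_\delta\rangle=-\langle\nu,\partial_\nu\zeta_\delta\rangle$. So both components of $\partial_\tau\zeta_\delta$ are controlled, and $\int_{B_1}|\partial_\tau\zeta_\delta|\,d\mu\le C\delta$.

Let $\Psi\in C_c^\infty(B_{1/4}\times\R^2)$. Apply \eqref{eq:curl} to $\varphi(p)=\Psi(p,\zeta_\delta(p))$, use (i), and let $\delta\to0$. We get
\begin{equation}\label{eq:transport}
\bigg|\int\big\langle J\nu(p),(\nabla_H\Psi)(p,\nu(p))\big\rangle\,d\mu(p)\bigg|\le C\sup|\Psi| ,
\end{equation}
where $\nabla_H$ acts on the first variable.

Let $V$ be the image of $\mu$ under $p\mapsto(p,\nu(p))$, multiplied by a cut-off function supported in $B_{1/4}$. The flow $(p,e)\mapsto(p\,(sJe,0),e)$ identifies $\HH\times S^1$ with the product of the space of oriented horizontal lines and the $s$-axis. By \eqref{eq:transport}, $\partial_sV$ is a finite measure. Disintegrate it with respect to a measure $\Pi$ on the space of lines, and integrate in $s$. This gives $V=f_L(s)\,ds\,d\Pi(L)$, where each $f_L$ has bounded variation. Hence $V$-almost every point $(L,s)$ is a point of continuity of $f_L$ with $f_L(s)>0$, so $f_L>0$ on an interval around $s$. As $V$ is concentrated over the closed set $\partial E$, for almost every $L$ such intervals are contained in $\partial E$.
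\end{proof}

\begin{thebibliography}{99}

\bibitem{BSCV} {\sc V.~Barone Adesi, F.~Serra Cassano, and D.~Vittone}, {\em The Bernstein problem for intrinsic graphs in Heisenberg groups and calibrations}, Calc. Var. Partial Differential Equations, 30 (2007), pp.~17--49.

\bibitem{BGG} {\sc E.~Bombieri, E.~De Giorgi, and E.~Giusti}, {\em Minimal cones and the Bernstein problem}, Invent. Math., 7 (1969), pp.~243--268.

\bibitem{CCM} {\sc L.~Capogna, G.~Citti, and M.~Manfredini}, {\em Regularity of non-characteristic minimal graphs in the Heisenberg group $\mathbb H^1$}, Indiana Univ. Math. J., 58 (2009), pp.~2115--2160.

\bibitem{CKL} {\sc W.-C.~Chen, W.-T.~Kao, and C.-K.~Lien}, {\em The sharp isoperimetric inequality in the first Heisenberg group}, arXiv:2610.07632, (2026).

\bibitem{CHY07} {\sc J.-H.~Cheng, J.-F.~Hwang, and P.~Yang}, {\em Existence and uniqueness for $p$-area minimizers in the Heisenberg group}, Math. Ann., 337 (2007), pp.~253--293.

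\bibitem{CHY09} {\sc J.-H.~Cheng, J.-F.~Hwang, and P.~Yang}, {\em Regularity of $C^1$ smooth surfaces with prescribed $p$-mean curvature in the Heisenberg group}, Math. Ann., 344 (2009), pp.~1--35.

\bibitem{CSV} {\sc E.~Cinti, J.~Serra, and E.~Valdinoci}, {\em Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom., 112 (2019), pp.~447--504.

\bibitem{DGNP} {\sc D.~Danielli, N.~Garofalo, D.-M.~Nhieu, and S.~Pauls}, {\em The Bernstein problem for embedded surfaces in the Heisenberg group $\mathbb H^1$}, Indiana Univ. Math. J., 59 (2010), pp.~563--594.

\bibitem{DS} {\sc S.~Dweik and F.~Santambrogio}, {\em $L^p$ bounds for boundary-to-boundary transport densities, and $W^{1,p}$ bounds for the BV least gradient problem in 2D}, Calc. Var. Partial Differential Equations, 58 (2019), no.~31.

\bibitem{FSSC} {\sc B.~Franchi, R.~Serapioni, and F.~Serra Cassano}, {\em Rectifiability and perimeter in the Heisenberg group}, Math. Ann., 321 (2001), pp.~479--531.

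\bibitem{GaR} {\sc M.~Galli and M.~Ritor\'e}, {\em Area-stationary and stable surfaces of class $C^1$ in the sub-Riemannian Heisenberg group $\mathbb H^1$}, Adv. Math., 285 (2015), pp.~737--765.

\bibitem{GiR} {\sc G.~Giovannardi and M.~Ritor\'e}, {\em The Bernstein problem for $(X,Y)$-Lipschitz surfaces in three-dimensional sub-Finsler Heisenberg groups}, Commun. Contemp. Math., 26 (2024).

\bibitem{GV} {\sc G.~Giovannardi and S.~Verzellesi}, {\em The Bernstein problem in higher dimensional Heisenberg groups}, arXiv:2610.13913, (2026).

\bibitem{Gor} {\sc W.~G\'orny}, {\em Local and nonlocal 1-Laplacian in Carnot groups}, arXiv:2001.02202, (2020).

\bibitem{GRS} {\sc W.~G\'orny, P.~Rybka, and A.~Sabra}, {\em Special cases of the planar least gradient problem}, Nonlinear Anal., 151 (2017), pp.~66--95.

\bibitem{HKLS} {\sc H.~Hakkarainen, R.~Korte, P.~Lahti, and N.~Shanmugalingam}, {\em Stability and continuity of functions of least gradient}, Anal. Geom. Metr. Spaces, 3 (2015), pp.~123--139.

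\bibitem{HRR} {\sc A.~Hurtado, M.~Ritor\'e, and C.~Rosales}, {\em The classification of complete stable area-stationary surfaces in the Heisenberg group $\mathbb H^1$}, Adv. Math., 224 (2010), pp.~561--600.

\bibitem{MRL} {\sc J.~Maz\'on, J.~Rossi, and S.~Segura de Le\'on}, {\em Functions of least gradient and 1-harmonic functions}, Indiana Univ. Math. J., 63 (2014), pp.~1067--1084.

\bibitem{Mon} {\sc R.~Monti}, {\em Isoperimetric problem and minimal surfaces in the Heisenberg group}, in Geometric Measure Theory and Real Analysis, CRM Series 17, Edizioni della Normale, Pisa, 2014, pp.~57--129.

\bibitem{Mon14} {\sc R.~Monti}, {\em Lipschitz approximation of $\mathbb H$-perimeter minimizing boundaries}, Calc. Var. Partial Differential Equations, 50 (2014), pp.~171--198.

\bibitem{MSCV} {\sc R.~Monti, F.~Serra Cassano, and D.~Vittone}, {\em A negative answer to the Bernstein problem for intrinsic graphs in the Heisenberg group}, Boll. Unione Mat. Ital. (9), 1 (2008), pp.~709--727.

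\bibitem{MV12} {\sc R.~Monti and D.~Vittone}, {\em Sets with finite $\mathbb H$-perimeter and controlled normal}, Math. Z., 270 (2012), pp.~351--367.

\bibitem{MV15} {\sc R.~Monti and D.~Vittone}, {\em Height estimate and slicing formulas in the Heisenberg group}, Anal. PDE, 8 (2015), pp.~1421--1454.

\bibitem{NSC} {\sc S.~Nicolussi and F.~Serra Cassano}, {\em The Bernstein problem for Lipschitz intrinsic graphs in the Heisenberg group}, Calc. Var. Partial Differential Equations, 58 (2019), no.~141.

\bibitem{NGR} {\sc S.~Nicolussi Golo and M.~Ritor\'e}, {\em Area-minimizing cones in the Heisenberg group $\mathbb H$}, Ann. Fenn. Math., 46 (2021), pp.~945--956.

\bibitem{Pau} {\sc S.~Pauls}, {\em $H$-minimal graphs of low regularity in $\mathbb H^1$}, Comment. Math. Helv., 81 (2006), pp.~337--381.

\bibitem{Rit} {\sc M.~Ritor\'e}, {\em Examples of area-minimizing surfaces in the sub-Riemannian Heisenberg group $\mathbb H^1$ with low regularity}, Calc. Var. Partial Differential Equations, 34 (2009), pp.~179--192.

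\bibitem{SV} {\sc O.~Savin and E.~Valdinoci}, {\em Some monotonicity results for minimizers in the calculus of variations}, J. Funct. Anal., 264 (2013), pp.~2469--2496.

\bibitem{Smi} {\sc S.~K.~Smirnov}, {\em Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows}, St. Petersburg Math. J., 5 (1994), pp.~841--867.

\bibitem{SWZ} {\sc P.~Sternberg, G.~Williams, and W.~Ziemer}, {\em Existence, uniqueness, and regularity for functions of least gradient}, J. Reine Angew. Math., 430 (1992), pp.~35--60.

\bibitem{You} {\sc R.~Young}, {\em Area-minimizing ruled graphs and the Bernstein problem in the Heisenberg group}, Calc. Var. Partial Differential Equations, 61 (2022), no.~142.

\end{thebibliography}

\end{document}
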